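\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Pr}{\mathbb P}

\title{A nearly optimal inverse theorem for the polynomial Littlewood--Offord problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a degree-$d$ polynomial $f$ of $n$ independent random signs takes some value with probability $\rho$. We prove that, apart from a small fraction of its coefficients, $f$ is a sum of $\log(2/\rho)(\log n)^{O(1)}$ products $gh$, in each of which $g$ is non-constant and has all its coefficients in $\{0,1\}$. The theorem holds for every $d$ and every $\rho$, and has a converse that matches it up to the power of $\log n$. Comparable structure theorems were known for linear polynomials, and for quadratic polynomials when $\rho\ge n^{-O(1)}$.

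We also prove a version for small-ball probabilities in any normed space. For variables that take $d+1$ consecutive integer values we obtain an exact identity for $f$, with no exceptional coefficients. The main ingredient is an analogue over the integers of the theorem that a biased tensor over a finite field has low partition rank.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{polynomial Littlewood--Offord problem} asks how much probability a low-degree polynomial of independent random variables can place on one point. Let $\F\in\{\mathbb R,\mathbb C\}$, let $\xi_1,\dots,\xi_n$ be independent Rademacher (uniform $\pm1$) random variables, and for $f\in\F[x_1,\dots,x_n]$ put
\[
\rho(f)=\sup_{z\in\F}\Pr[f(\xi_1,\dots,\xi_n)=z].
\]
The extremal form of the problem is now settled: if $f$ has degree $d$ and $\Omega(n^d)$ nonzero coefficients, then $\rho(f)=O(n^{-1/2})$. For $d=1$ this is due to Erd\H os~\cite{Erd45}, after Littlewood and Offord~\cite{LO43}. For higher degrees see \cite{CTV06,MNV16,KS25} and the recent note of Grebennikov~\cite{Gre26}.

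The \emph{inverse} problem, introduced by Tao and Vu~\cite{TV09}, asks for the structure in $f$ that accounts for a given value of $\rho(f)$. For linear $f$ this structure is arithmetic. The simplest statement, from \cite{TV09}, is that there are numbers $h_1,\dots,h_r$, with $r\le\log_2(1/\rho(f))$, such that every degree-$1$ coefficient of $f$ is a $\{-1,0,1\}$-combination of them. When $\rho(f)\ge n^{-O(1)}$, the theorem of Nguyen and Vu~\cite{NV11} gives a much more precise description by generalised arithmetic progressions. Smaller probabilities matter in random matrix theory, and are treated for example in \cite{RV08,FJLS21}.

For $d\ge2$ there is a second source of concentration, since a product vanishes whenever one of its factors does. Nguyen~\cite{Ngu12,Ngu11} proved that a quadratic form with $\rho(f)\ge n^{-O(1)}$ must exhibit a mixture of low-rank and arithmetic structure. The algebraic side, again for polynomially large probabilities, has been studied by Costello~\cite{Cos13}, Kwan and Sauermann~\cite{KS20}, Jin, Kwan, Sauermann and Wang~\cite{JKSW}, and Grebennikov and Kwan~\cite{GK25}. The authors of \cite{JKSW} single out the interaction of algebraic and arithmetic structure as a long-term goal of the subject. To our knowledge, no theorem in the literature describes both kinds of structure for general polynomials of degree $d\ge3$, or for any $d\ge2$ when $\rho(f)$ is smaller than every power of $n$.

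In this paper we give such a description in every degree and for every value of $\rho(f)$. One definition covers both kinds of structure.

\begin{definition}
A \emph{binary product} of degree $d$ is a polynomial $gh$, where $g$ is homogeneous, has degree between $1$ and $d$, and has all its coefficients in $\{0,1\}$, and $h$ is an arbitrary homogeneous polynomial of degree $d-\deg g$. Two $n$-variable polynomials of degree at most $d$ are \emph{$\eps$-close} if they differ in at most $\eps n^d$ of their degree-$d$ coefficients.
\end{definition}

In a sum of $r$ binary products, the terms with $\deg g=d$ have constant $h$. They add up to a polynomial whose coefficients lie in a generalised arithmetic progression with at most $2^r$ elements. The other terms add up to a polynomial of Schmidt rank at most $r$, with an arithmetic constraint on one factor of each product. Some such constraint is needed: a product of two generic linear forms has Schmidt rank $1$, but its point probabilities are exponentially small.

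\begin{theorem}\label{thm:main}
For every $d\ge1$ there is a constant $C$ with the following property. Let $n\ge3$, $\eps\in(0,1]$ and $r\ge0$, and let $f\in\F[x_1,\dots,x_n]$ have degree at most $d$. Then at least one of the following holds:
\begin{enumerate}[label=\textbf{A\arabic*}]
\item $f$ is $\eps$-close to a sum of at most $r$ binary products of degree $d$, or
\item $\rho(f)\le2\exp\big(-\eps^dr/(\log n)^C\big)$.
\end{enumerate}
\end{theorem}

Every form of degree $d$ is a sum of $n$ binary products (take $g=x_i$), so for fixed $\eps$ the theorem has content down to $\rho(f)=\exp(-n/(\log n)^{O(1)})$.

Theorem~\ref{thm:main} has a converse. Given binary products $g_1h_1,\dots,g_rh_r$, each $g_k$ takes at most $n^d+1$ values on $\{-1,1\}^n$. Hence for suitable integers $c_k$ the polynomial $\sum_k(g_k-c_k)h_k$, whose degree-$d$ part is $\sum_kg_kh_k$, vanishes with probability at least $(n^d+1)^{-r}$. We obtain the following.

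\begin{corollary}
Let $\rho_\eps(f)$ be the largest value of $\rho(f')$ over all $f'$ that are $\eps$-close to $f$. Let $r_\eps(f)$ be the least $r$ such that $f$ is $\eps$-close to a sum of $r$ binary products. Then
\[
\frac{\eps^d\,r_{2\eps}(f)}{(\log n)^C}-\log2\;\le\;\log\frac1{\rho_\eps(f)}\;\le\;r_\eps(f)\log(n^d+1).
\]
\end{corollary}

Allowing $\eps n^d$ exceptional coefficients is the convention of \cite{Cos13,JKSW}. In our proof they are needed only because a variable with two values cannot be differenced $d$ times. Our second result shows that with $d+1$ values the whole polynomial can be described, including its lower-order terms.

\begin{theorem}\label{thm:exact}
Fix $d\ge1$ and a finitely supported distribution on $\Z$ whose support contains $d+1$ consecutive integers. There is a constant $C$ with the following property. Let $n\ge3$, let $X=(X_1,\dots,X_n)$ have independent entries with this distribution, and let $f\in\F[x_1,\dots,x_n]$ have degree at most $d$. Suppose that $\Pr[f(X)=z]\ge\rho>0$, and put $t=(\log n)^C\log(2/\rho)$. Then there is a polynomial identity
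\[
f-z=\sum_{k=1}^r(g_k-c_k)h_k,\qquad r\le t,
\]
where each $g_kh_k$ is a binary product of degree at most $d$, each $c_k$ is an integer, and
\[
\Pr[g_k(X)=c_k\text{ for all }k]\ge e^{-t}.
\]
\end{theorem}

The conclusion of Theorem~\ref{thm:exact} implies its hypothesis with $e^{-t}$ in place of $\rho$. In other words, up to a polylogarithmic factor in the exponent, every atom of $f(X)$ is explained by a short system of polynomial equations with $\{0,1\}$ coefficients and integer right-hand sides.

Our third result concerns small-ball probabilities. It contains Theorem~\ref{thm:main} as the case $\eta=0$. We now allow $f$, and the factors $h$, to have coefficients in any real normed space. The bounds do not depend on this space, so the theorem also applies to systems of arbitrarily many polynomials.

\begin{theorem}\label{thm:ball}
For every $d\ge1$ there is a constant $C$ with the following property. Let $n\ge3$, $\eps\in(0,1]$ and $\eta\ge0$. Let $f$ be an $n$-variable polynomial of degree at most $d$ with coefficients in a real normed space, and suppose that $\Pr[\|f(\xi_1,\dots,\xi_n)-z\|\le\eta]\ge\rho>0$ for some $z$. Then $f$ is $\eps$-close to a polynomial
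\[
g_1h_1+\dots+g_rh_r+E,\qquad r\le\eps^{-d}(\log n)^C\log(2/\rho),
\]
where the $g_kh_k$ are binary products of degree $d$ and every coefficient of $E$ has norm at most $\eta\exp((\log n)^C)$. If $f$ is a $d$-multilinear form, then $f$ is equal to such a polynomial, with $r\le(\log n)^C\log(2/\rho)$.
\end{theorem}

\begin{remark}
These results are analogues of the theorem that a biased polynomial or tensor over a finite field has low rank. That line of work began with Green and Tao~\cite{GT09}. Polynomial bounds are due to Janzer~\cite{Jan20} and Mili\'cevi\'c~\cite{Mil19}. After work of Cohen and Moshkovitz~\cite{CM23} and Moshkovitz and Zhu~\cite{MZ22,MZ26}, Chen and Ye~\cite{CY26} recently obtained a linear bound over every finite field. We use ideas from these papers (see Section~\ref{sec:outline}), but we do not see how to apply their theorems. Reduction modulo a prime forgets the size of the coefficients, and size is what we need to control.
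\end{remark}

\subsection{Further directions}
The powers of $\log n$ in our bounds are unimportant when $\log(1/\rho)\ge n^{\Omega(1)}$, but they are a real loss when $\rho\ge n^{-O(1)}$. In that range the theorems of \cite{NV11,Ngu12} remain sharper for $d\le2$, and our results do not address the exponents conjectured in \cite{Cos13,JKSW}. We mention two questions.
\begin{enumerate}[label=\textbf{Q\arabic*}]
\item Is every $f$ of degree $d$ $\eps$-close to a sum of $O_{d,\eps}(\log(2/\rho(f)))$ binary products?
\item Does Theorem~\ref{thm:exact} hold for Rademacher variables, as an identity of functions on $\{-1,1\}^n$?
\end{enumerate}

\subsection{Organisation of the paper}
Section~\ref{sec:outline} states our main technical result, Theorem~\ref{thm:tensor}, and outlines its proof. Section~\ref{sec:prelim} contains conventions and basic facts, and Section~\ref{sec:linear} treats the base cases. The inductive step occupies Sections~\ref{sec:variety}--\ref{sec:halving}. Theorems~\ref{thm:exact} and~\ref{thm:ball} are deduced in Section~\ref{sec:deduction}.

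\subsection{Notation}
We write $[d]=\{1,\dots,d\}$ and $B(K)=\{y\in\Z^n:\|y\|_\infty\le K\}$, and $e_1,\dots,e_n$ is the standard basis of $\Z^n$. For a positive integer $H$, let $\mu_H$ be the law of $y-y'$, where $y,y'$ are independent and uniform in $\{0,\dots,H-1\}^n$. For $S\subseteq[d]$, a function of $u_1,\dots,u_d\in\Z^n$ is \emph{$S$-linear} if it depends only on $(u_j)_{j\in S}$ and is additive in each of these vectors. Its \emph{entries} are its values at tuples of basis vectors. An \emph{integer form} is an integer-valued $S$-linear function with $S\ne\emptyset$, and its \emph{height} is the largest absolute value of an entry. Logarithms without a subscript are natural.

\section{Proof outline}\label{sec:outline}

Decoupling reduces our theorems to a statement about multilinear maps. For the induction it is essential to allow a general target, even if one only wants point probabilities.

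A \emph{seminormed group} is an abelian group $G$ with a function $|\cdot|:G\to[0,\infty]$ such that $|0|=0$, $|-y|=|y|$ and $|y+y'|\le|y|+|y'|$. The \emph{discrete} seminorm has $|y|=\infty$ for all $y\ne0$.

\begin{definition}
A $d$-linear map $T:(\Z^n)^d\to G$ is \emph{$(r,M)$-structured} if it is a sum of at most $r$ terms $gh$, where, for some non-empty $S\subseteq[d]$ depending on the term, $g$ is an $S$-linear integer form of height at most $M$ and $h$ is a $([d]\setminus S)$-linear map to $G$. (If $S=[d]$ then $h$ is an element of $G$.) We say that $T$ is \emph{$(r,M)$-decomposable} if $qT=T_1+E$, where $1\le q\le M$ is an integer, $T_1$ is $(r,M)$-structured, and every entry of $E$ has seminorm at most $M$.
\end{definition}

\begin{theorem}\label{thm:tensor}
For every $d\ge1$ there are constants $c_d,C_d\ge1$ with the following property. Let $L\ge2$ and $0<a\le2^L$, and let $H\ge\max(n^2,\exp(L^{C_d}))$ be an integer. Let $G$ be a seminormed group and let $T:(\Z^n)^d\to G$ be $d$-linear. Suppose that for independent $u_1,\dots,u_d\sim\mu_H$ we have
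\begin{equation}\label{eq:hyp}
\Pr\big[|T(u_1,\dots,u_d)|\le1\big]\ge H^{-a}.
\end{equation}
Then $T$ is $(aL^{c_d},H^{L^{c_d}})$-decomposable.
\end{theorem}

We prove Theorem~\ref{thm:tensor} by induction on $d$. For fixed $d$, we repeatedly subtract a structured map from a multiple of $T$ so as to halve the exponent $a$. Each halving weakens the seminorm, by treating short integer combinations of a few elements of $G$ as small. A halving has three parts.

First, we find a few integer forms in $z=(z_1,\dots,z_{d-1})$ such that, at \emph{every} common zero $z$ in a large box, the linear map $T(z,\cdot)$ takes few well-separated values. Let $V$ be the set of common zeros.

Second, we choose $x\in V$ to maximise the number of values taken by $T(x,\cdot)$ and by the partial derivatives of the forms defining $V$. This point plays the role of a generic smooth point. An interpolation argument shows that along any polynomial curve in $V$ through $x$, the approximate kernels of these linear maps can be continued polynomially, after passing to a subset of small index.

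Third, for many tuples $u=(u_1,\dots,u_d)$ we construct a curve $z(s)$ in $V$ and a polynomial $v(s)$, with initial directions determined by $u$, such that $T(z(s),v(s))$ has small coefficients. Using the theorem for smaller $d$, we arrange that the relevant coefficients of $z$ and $v$ are multilinear in $u$. One coefficient of $T(z(s),v(s))$ is then a multiple of $T(u)$, plus a structured map, plus a term that is small in the weakened seminorm.

Several of these ideas have precedents over fields. Obtaining a decomposition by differentiating at a generic point is the method of \cite{CM23,MZ22}, developed further in \cite{MZ26}. Chen and Ye~\cite{CY26} subtract a low-rank form to reduce the analytic rank by a fixed factor. Our first part adapts arguments of Mili\'cevi\'c~\cite{Mil19,Mil25}, and interpolation along polynomial curves is used for a different purpose by Methawisal~\cite{Met26}. Our additional difficulty is that we cannot invert matrices: Cramer's rule gives heights $H^{\Omega(a)}$, and a division may destroy the seminorm bounds. We therefore replace ranks by packing numbers, and replace each matrix inversion by an application of Theorem~\ref{thm:tensor} for a smaller $d$ and a different seminorm.

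\section{Preliminaries}\label{sec:prelim}

The following conventions hold up to the end of Section~\ref{sec:halving}. The parameters $L,a,H,n$ are as in Theorem~\ref{thm:tensor}. We write $X\lesssim Y$ if $X\le L^cY$ for some $c$ depending only on $d$. As $L\ge2$, this notation absorbs constant factors. A number is \emph{moderate} if it is at most $H^X$ for some $X\lesssim1$.

The constant $C_d$ is chosen last, and none of the implicit exponents depends on it. So we may assume that any quantity of size $\exp(L^{O_d(1)})$ arising in the proof is less than $H$. In particular this applies to quantities that are $\lesssim a$. When $d\ge2$ we assume Theorem~\ref{thm:tensor} for all smaller orders, with $c_1\le\dots\le c_{d-1}$, and we put
\[
\kappa=L^{c_{d-1}},\qquad a_0=1/(12\kappa).
\]
Thus $1\lesssim a_0$, and we may assume that $H^{a_0}\ge16$.

\begin{definition}
Let $A:\Z^n\to G$ be additive. The \emph{packing number} $N(A;K,\theta)$ is the largest size of a set $Y\subseteq B(K)$ with $|A(y-y')|>\theta$ for all distinct $y,y'\in Y$. Such a set is called \emph{$\theta$-separated}.
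\end{definition}

Clearly $N(A;K,\theta)$ is non-decreasing in $K$ and non-increasing in $\theta$, and $N(qA;K,q\theta)\le N(A;K,\theta)$ for positive integers $q$.

\begin{fact}\label{fact:packing}
Let $A,A_1,\dots,A_k:\Z^n\to G$ be additive.
\begin{enumerate}[(a)]
\item $B(K)$ can be coloured with $N(A;K,\theta)$ colours so that $|A(y-y')|\le2\theta$ whenever $y,y'$ have the same colour.
\item $N(A_1+\dots+A_k;K,2k\theta)\le\prod_iN(A_i;K,\theta)$.
\item If $\Pr_{y\sim\mu_H}[|Ay|\le\theta]\ge\delta$, then $N(A;\sqrt H,2\theta)\le8/\delta$, and $N(A;H^m,H^{3m}\theta)\le(8/\delta)^{3m}$ for every positive integer $m$.
\end{enumerate}
\end{fact}

\begin{proof}
For (a), take a largest $\theta$-separated set and colour each $y$ by an element $y_0$ of this set with $|A(y-y_0)|\le\theta$. For (b), take the product of the colourings from (a).

For (c), there is a point $y'$ such that $X=\{y\in\{0,\dots,H-1\}^n:|A(y-y')|\le\theta\}$ has at least $\delta H^n$ elements. The translates of $X$ by a $2\theta$-separated subset of $B(\sqrt H)$ are disjoint. They lie in a box with at most $(H+2\sqrt H)^n\le8H^n$ points, since $H\ge n^2$. This gives the first bound. For the second, let $K=\lfloor\sqrt H\rfloor\ge H^{1/3}$. Write each $y\in B(H^m)$ as $\sum_{0\le i<3m}K^iy_i$ with $y_i\in B(K)$, and colour $y$ by the colours that (a) assigns to the $y_i$. Two points of the same colour satisfy $|A(y-y')|\le4K^{3m}\theta\le H^{3m}\theta$.
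\end{proof}

\section{Linear maps and small exponents}\label{sec:linear}

The next lemma begins with the dissociation argument of Tao and Vu~\cite{TV09}. The rest of its proof produces a common denominator.

\begin{lemma}\label{lem:linear}
Let $M\ge2$ and $r\ge0$ be integers, and suppose that $N(A;(r+1)M^2,\theta)<M^{r+1}$. Then there are an integer $1\le q\le M^2$ and vectors $w_1,\dots,w_r\in B(M)$ and $\ell_1,\dots,\ell_r\in B(7nM^3)$ such that the map $\Pi y=\sum_k(\ell_k\cdot y)w_k$ satisfies
\[
|A(qe_i-\Pi e_i)|\le7nM^2\theta\qquad\text{for all }i\in[n].
\]
\end{lemma}

\begin{proof}
Choose a maximal sequence $w_1,w_2,\dots$ in $B(M)$ such that the combinations $\sum_k\lambda_kw_k$ with integers $0\le\lambda_k<M$ are distinct and $\theta$-separated. By assumption it has at most $r$ terms, and we pad it with zeros to length $r$. Let $U$ be the symmetric set of all $y\in\Z^n$ with $|A(y-\sum_k\lambda_kw_k)|\le\theta$ for some integers $|\lambda_k|<M$. By maximality, every $w\in B(M)$ has an integer $1\le q(w)<M$ with $q(w)w\in U$.

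Let $F=\prod_j\Z/q(e_j)\Z$, and represent its elements by the integer vectors $w$ whose $j$th coordinate lies in $[0,q(e_j))$. For some $q'<M$, the set $X=\{w\in F:q(w)=q'\}$ has density at least $1/M$ in $F$. The subgroup generated by $X$ has some index $q''\le M$. Every element of this subgroup is a sum of at most $3M$ elements of $\pm X$. Otherwise, the points at distances $0,3,\dots,3M$ along a geodesic in the Cayley graph would give $M+1$ disjoint translates of $X$.

The image of $q''e_i$ lies in this subgroup. So in $\Z^n$ we can write $q''e_i$ as a sum of at most $3M$ elements of $\pm X$ and a vector $\sum_j\nu_jq(e_j)e_j$. Comparing coordinates gives $|\nu_j|\le4M$. Put $q=q'q''$. Multiplying by $q'$, we see that $qe_i$ is a sum of at most $3M+4nM^2\le7nM^2$ elements of $U$. Add up the corresponding coefficients $\lambda_k$, and take the result as the $i$th coordinate of $\ell_k$.
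\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor} for $d=1$]
By Fact~\ref{fact:packing}(c), $N(T;H^3,H^9)\le(8H^a)^9<H^{9a+1/2}$. Apply Lemma~\ref{lem:linear} with $M=H$ and $r=\lfloor9a+1/2\rfloor\le18a$. Since $T\Pi y=\sum_k(\ell_k\cdot y)Tw_k$, the map $T$ is $(18a,H^{O(1)})$-decomposable.
\end{proof}

From here to the end of Section~\ref{sec:halving} we assume that $d\ge2$.

\begin{lemma}\label{lem:small}
If \eqref{eq:hyp} holds with $a\le a_0$, then $T$ is $(0,M)$-decomposable for some moderate $M$.
\end{lemma}

\begin{proof}
We may assume that $a=a_0$. With probability at least $H^{-a}/2$ over $z\sim\mu_H^{d-1}$, we have $\Pr_{y\sim\mu_H}[|T(z,y)|\le1]\ge H^{-a}/2$. For such $z$, Fact~\ref{fact:packing}(c) gives $N(T(z,\cdot);\sqrt H,2)\le16H^a<\lfloor H^{3a}\rfloor$. Apply Lemma~\ref{lem:linear} with $r=0$ and $M=\lfloor H^{3a}\rfloor$, noting that $M^2\le\sqrt H$. We obtain $q(z)\le H^{6a}$ with $|q(z)T(z,e_i)|\le H^2$ for all $i$. Some value $q$ occurs as $q(z)$ with probability at least $H^{-8a}$.

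Now apply Theorem~\ref{thm:tensor} to the $(d-1)$-linear map $z\mapsto(qT(z,e_i))_{i\in[n]}$, where $G^n$ has the seminorm $H^{-2}\max_i|y_i|$. Since $8a\kappa<1$, the structured part of the resulting decomposition is empty.
\end{proof}

\section{A variety on which every slice takes few values}\label{sec:variety}

For a family $\mc G$ of integer forms in $z=(z_1,\dots,z_{d-1})$, let $V(\mc G)\subseteq(\Z^n)^{d-1}$ be its set of common zeros.

\begin{lemma}\label{lem:variety}
Suppose that \eqref{eq:hyp} holds with $a\ge a_0$, and let $m\lesssim1$ be a positive integer. There are moderate positive integers $q,\theta$ and a family $\mc G$ of $\lesssim a$ integer forms of moderate height such that
\[
\log_HN(qT(z,\cdot);H^m,\theta)\lesssim a\qquad\text{for all }z\in V(\mc G)\cap B(H^m)^{d-1}.
\]
\end{lemma}

\begin{proof}
Theorem~\ref{thm:tensor} with parameters $d-1$, $2a$ and $L+1$ provides $(r,M)$-decompositions, for some $r\lesssim a$ and some moderate integer $M$. Put $R=nH^m$, $R'=R+H^m$ and $\theta_0=M(nR')^{d-1}$. Let $b$ be a parameter to be chosen, and call $z$ \emph{$q$-bad} if $\Pr_{y\sim\mu_H}[|qT(z,y)|\le\theta_0]<H^{-b}$. Define
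\[
\sigma(y)=\sum_{q=1}^M\mu_{R'}^{d-1}\big(\{z:z\text{ is $q$-bad and }|qT(z,y)|\le\theta_0\}\big).
\]
For $y\sim\mu_H$ we have $\mathbb E\sigma(y)\le MH^{-b}$. Also, with probability at least $H^{-a}/2$ over $y$,
\[
\mu_H^{d-1}(\{z:|T(z,y)|\le1\})\ge H^{-a}/2\ge H^{-2a}.
\]
Fix such a $y$ with $\sigma(y)\le2MH^{a-b}$. Take an $(r,M)$-decomposition of $T(\cdot,y)$, with multiplier $q$ and integer forms $\mc G$, and let $V=V(\mc G)$. Then $|qT(z,y)|\le\theta_0$ on $V\cap B(R')^{d-1}$. Hence
\begin{equation}\label{eq:bad}
\mu_{R'}^{d-1}(\{z\in V:z\text{ is $q$-bad}\})\le2MH^{a-b}.
\end{equation}

Fix $z\in V\cap B(H^m)^{d-1}$ and let $v\sim\mu_R^{d-1}$. Let $\mc E$ be the event that $\prod_j\{z_j,v_j\}\subseteq V$. Expose $v_1,\dots,v_{d-1}$ in order. At step $j$ we need $v_j$ to satisfy at most $2^dr$ homogeneous linear equations. Each of the corresponding linear forms takes a moderate number of values on $\{0,\dots,R-1\}^n$. The probability that they all vanish at $v_j$ is a collision probability, so it is at least the reciprocal of the number of their joint values. Therefore $\Pr[\mc E]\ge H^{-b'}$ for some $b'\lesssim a$ that does not depend on $b$.

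For $S\subseteq[d-1]$, let $z^S$ have $j$th component $v_j+z_j$ if $j\in S$, and $v_j$ otherwise. On $\mc E$, all the points $z^S$ lie in $V$. A coordinate of $\mu_R$ has mass function $(R-|k|)_+/R^2$. So a translate of $\mu_R$ by an element of $B(H^m)$ is pointwise at most $(R'/R)^{2n}\mu_{R'}\le8\mu_{R'}$. By \eqref{eq:bad}, the probability that some $z^S$ is a $q$-bad point of $V$ is at most $16^dMH^{a-b}$. As $1\lesssim a$, we can choose $b\lesssim a$ to make this less than $H^{-b'}$.

There is then an outcome of $v$ for which no $z^S$ is $q$-bad. Since $T(z,\cdot)=\sum_S(-1)^{d-1-|S|}T(z^S,\cdot)$, the lemma follows from Fact~\ref{fact:packing}(b) and (c), with $\theta=2^dH^{3m}\theta_0$.
\end{proof}

\section{Lifting kernels along curves}\label{sec:stable}

Fix $T$ and $\mc G$, and let $V=V(\mc G)$. For $z\in(\Z^n)^{d-1}$ we define additive maps $A_1(z),\dots,A_d(z)$ on $\Z^n$. Put $A_d(z)=T(z,\cdot)$. For $j<d$, let $A_j(z)y$ be the integer vector with entries $g(z_1,\dots,z_{j-1},y,z_{j+1},\dots,z_{d-1})$, where $g$ ranges over the forms in $\mc G$ that involve the $j$th variable. For $j<d$ the target of $A_j(z)$ carries the discrete seminorm.

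\begin{definition}
A \emph{curve} is a tuple $z(s)=(z_1(s),\dots,z_{d-1}(s))$ of polynomials with coefficients in $\Z^n$ on which every form in $\mc G$ vanishes identically. Its \emph{degree} is $\sum_j\deg z_j$, where constants have degree $0$. Its \emph{size} is the largest $\ell^\infty$ norm of a non-constant coefficient. A \emph{$K$-lift along $z$ in direction $j$} is a polynomial $v(s)$ with coefficients in $B(K)$ such that every coefficient of $A_j(z(s))v(s)$ has seminorm at most $K$. We call it a lift \emph{of} $v(0)$.
\end{definition}

For $j<d$, a lift satisfies $A_j(z(s))v(s)=0$ exactly.

\begin{lemma}\label{lem:stable}
Let $m,I\ge2$ be integers with $m,I\lesssim1$. Suppose that $N(A_j(z);H^{m+1},1)\le H^b$ for all $j\in[d]$ and all $z\in V\cap B(H^{m+1})^{d-1}$. Then there are a point $x\in V\cap B(H^{m+1})^{d-1}$ and an integer $1\le q\le H$ such that the following holds after $T$ is replaced by $qT$.

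Let $z$ be a curve with $z(0)=x$, of size at most $H^m$ and degree at most $e$, for some integer $1\le e\le(4I)^d$. Let $j\in[d]$ and $1\le K\le H^m$. Then the set
\[
\{y\in B(K):|A_j(x)y|\le K\}
\]
can be coloured with at most $H^{2dmb/I}$ colours so that the difference of any two points of the same colour has an $H^2K$-lift along $z$ in direction $j$, of degree at most $Ie$.
\end{lemma}

\begin{proof}
Put $J=2I(4I)^d$, $Q=J!$ and $\Delta=J^{4J}$. By our conventions, $8I\Delta^I\le H$. If $P(s)$ is a polynomial of degree at most $J'\le J$ with coefficients in an abelian group, Lagrange interpolation gives
\[
J'!\,P(s)=\sum_{\sigma=0}^{J'}(-1)^{J'-\sigma}\binom{J'}{\sigma}\prod_{\substack{0\le\tau\le J'\\ \tau\ne\sigma}}(s-\tau)\cdot P(\sigma).
\]
So in a seminormed group,
\begin{equation}\label{eq:interp}
\text{every coefficient of $QP$ has seminorm at most }\frac\Delta8\max_{0\le\sigma\le J'}|P(\sigma)|.
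\end{equation}

\medskip\noindent\textbf{Choosing the point.}
For $0\le i\le I$, $j\in[d]$ and $k\in[m]$, let
\[
\phi_{i,j,k}(z)=\log_HN\big(Q^{I-i}A_j(z);\ \Delta^iH^k,\ \Delta^{I-i}H^k\big).
\]
Let $\Phi_i$ be the maximum of $\sum_{j,k}\phi_{i,j,k}(z)$ over the finite non-empty set $V_i=V\cap B(i\Delta H^m)^{d-1}$. Since $Q\le\Delta$, our assumption gives $0\le\Phi_i\le dmb$. Hence there is $i<I$ with $\Phi_{i+1}-\Phi_i\le dmb/I$. Fix this $i$, let $x\in V_i$ attain $\Phi_i$, and put $q=Q^{I-i}$.

\medskip\noindent\textbf{Counting polynomials.}
Let $z$ be a curve as in the statement, and put $D=Ie$. Then $D+e\le J$, and $z(\sigma)\in V_{i+1}$ for $\sigma=0,\dots,D+e$. Fix $j$ and $k$ for the moment, and write $R=\Delta^iH^k$, $\theta=\Delta^{I-i}H^k$ and $A(s)=qA_j(z(s))$. Let $\Lambda$ be the set of values $v(0)$, where $v$ has degree at most $D$ and coefficients in $B(4R)$, and all coefficients of $A(s)v(s)$ have seminorm at most $\theta/4$. The set $\Lambda$ is symmetric and contains $0$.

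Let $Y\subseteq B(R)$ be a largest $\theta$-separated set for $A(0)$. Let $Y'=Y'_{j,k}$ be a maximal subset of
\[
\{y\in B(R):|A(0)y|\le\theta/4\}
\]
in which no two distinct elements differ by an element of $\Lambda$. Distinct pairs in $Y\times Y'$ have sums whose difference $w$ lies outside $\Lambda$. Indeed, if their first components agree then this holds by the choice of $Y'$, and otherwise $|A(0)w|>\theta/2$. In particular $|Y+Y'|=|Y||Y'|$.

We claim that
\begin{equation}\label{eq:count}
(D+1)\big(\phi_{i,j,k}(x)+\log_H|Y'_{j,k}|\big)\le\sum_{\sigma=0}^{D+e}\phi_{i+1,j,k}(z(\sigma)).
\end{equation}
Consider the $(|Y||Y'|)^{D+1}$ polynomials $\sum_{l=0}^Dy_ls^l$ with all $y_l\in Y+Y'$. Their values at $\sigma=0,\dots,D+e$ lie in $B(\Delta R)$. If \eqref{eq:count} fails, then by Fact~\ref{fact:packing}(a) two of them have a difference $v\ne0$ with
\[
|Q^{I-i-1}A_j(z(\sigma))v(\sigma)|\le2\theta/\Delta\qquad\text{for }\sigma=0,\dots,D+e.
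\]
By \eqref{eq:interp}, all coefficients of $A(s)v(s)$ have seminorm at most $\theta/4$. Dividing $v$ by the largest possible power of $s$, we find that its lowest nonzero coefficient lies in $\Lambda$. This coefficient is a difference of two distinct elements of $Y+Y'$, a contradiction. So \eqref{eq:count} holds.

Summing \eqref{eq:count} over $j$ and $k$ gives
\[
\Phi_i+\sum_{j,k}\log_H|Y'_{j,k}|\le\frac{D+e+1}{D+1}\Phi_{i+1}\le\Big(1+\frac1I\Big)\Phi_{i+1}\le\Phi_i+\frac{2dmb}I.
\]
All terms of the sum are non-negative, so $|Y'_{j,k}|\le H^{2dmb/I}$ for every $j$ and $k$.

\medskip\noindent\textbf{The colouring.}
Given $j$ and $K$, take the least $k\ge1$ with $K\le H^k$. Then $K\le R$, and $K\le\theta/4$ because $i<I$. By maximality, each $y\in B(K)$ with $|A(0)y|\le K$ lies in $y_0+\Lambda$ for some $y_0\in Y'$. Colour $y$ by $y_0$. Two points of the same colour differ by an element of $\Lambda-\Lambda$. This gives the required lift, since $\max(8R,\theta/2)\le H^{k+1}\le H^2K$. For $j<d$ the factor $q$ in $A(s)$ has no effect, because the target is torsion-free and its seminorm is discrete.
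\end{proof}

\section{Halving the exponent}\label{sec:halving}

For a list $\mathbf b=(b_1,\dots,b_r)$ of elements of a seminormed group, we define a new seminorm by
\[
|y|_{\mathbf b}=\inf_{\lambda\in\Z^r}\Big(\|\lambda\|_\infty+\Big|y-\sum_k\lambda_kb_k\Big|\Big).
\]
Choosing a suitable $\lambda$ for each entry separately proves the following.

\begin{fact}\label{fact:entries}
If $K\ge1$ and all entries of an $S$-linear map $E$ satisfy $|\cdot|_{\mathbf b}\le K$, then $E=\sum_k\lambda_kb_k+E'$, where the $\lambda_k$ are $S$-linear integer forms of height at most $2K$ and all entries of $E'$ satisfy $|\cdot|\le2K$.
\end{fact}

\begin{lemma}\label{lem:halving}
Suppose that \eqref{eq:hyp} holds with $a\ge a_0$. Then there are moderate positive integers $q,K$, an integer $r\lesssim a$, a list $\mathbf b$ of at most $r$ elements of $G$, and a $d$-linear map $T'$, such that $qT-T'$ is $(r,K)$-structured and
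\[
\Pr_{u\sim\mu_H^d}\big[|T'(u)|_{\mathbf b}\le K\big]\ge H^{-a/2}.
\]
\end{lemma}

We first show that this completes the induction.

\begin{proof}[Proof of Theorem~\ref{thm:tensor} assuming Lemma~\ref{lem:halving}]
The map $T'$ satisfies \eqref{eq:hyp} with exponent $a/2$ for the seminorm $|\cdot|_{\mathbf b}/K$. Suppose that it is $(r',M')$-decomposable for this seminorm, say $q'T'=T_1+E$. Then
\[
q'qT=q'(qT-T')+T_1+E.
\]
Absorb $q'$ into the $G$-valued factors of the first term, and apply Fact~\ref{fact:entries} to $E$. This shows that $T$ is $(r'+2r,\,2qKM')$-decomposable for the original seminorm.

After at most $L+\log_2(1/a_0)+1\lesssim1$ halvings, the exponent is at most $a_0$ and Lemma~\ref{lem:small} applies. The total number of terms is $\lesssim a+a/2+\dots\lesssim a$. A product of $\lesssim1$ moderate numbers is moderate, so the theorem follows.
\end{proof}

The proof of Lemma~\ref{lem:halving} imposes a sequence of conditions on $u$. The next definition keeps track of their probability.

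\begin{definition}
A \emph{$\gamma$-tower of length $0$} consists of the empty tuple. A \emph{$\gamma$-tower of length $j$} is obtained from a $\gamma$-tower $\mc U'$ of length $j-1$ as follows. For each $u'\in\mc U'$, colour $\{0,\dots,H-1\}^n$ with at most $H^\gamma$ colours, and take all tuples $(u',y-y')$ where $y$ and $y'$ have the same colour.
\end{definition}

\begin{fact}\label{fact:tower}
A $\gamma$-tower $\mc U$ of length $j$ has $\mu_H^j(\mc U)\ge H^{-j\gamma}$. The common zeros in $\mc U$ of $p$ integer forms of height at most $H^\kappa$ contain a $(\gamma+O_d(\kappa p))$-tower of length $j$.
\end{fact}

\begin{proof}
Two independent uniform points have the same colour with probability at least $H^{-\gamma}$, which gives the first assertion. For the second, treat each $S$-linear form at level $i=\max S$. For fixed $u_1,\dots,u_{i-1}$ it is a linear function of $u_i$ with $H^{O_d(\kappa)}$ values on $\{0,\dots,H-1\}^n$. Refine the colouring at level $i$ according to this value.
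\end{proof}

We also need exponents that allow the one variable $s$ to imitate $d-1$ variables. For $j\in[d-1]$ let $\omega_j=d^{d+1}+d^j$. Put $\omega_S=\sum_{j\in S}\omega_j$ and $\omega=\omega_{[d-1]}$. For $j\in[d]$, let $\Omega_j$ be the set of non-negative integer combinations of $\omega_1,\dots,\omega_{j-1}$.

\begin{fact}\label{fact:unique}
Each $\omega_S$ has only one representation as a non-negative integer combination of $\omega_1,\dots,\omega_{d-1}$.
\end{fact}

\begin{proof}
If $\sum_jk_j\omega_j=\omega_S$ then $\sum_jk_j\le|S|\le d-1$, because $\omega_S<(|S|+1)d^{d+1}$. Now compare base-$d$ digits.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:halving}]
In this proof, \emph{bounded} means at most $H^{O_d(\kappa)}$. The construction below has $O_d(1)$ steps. Each step increases the bounds on lifts and on heights by a factor $H^{O_d(\kappa)}$, where the implicit constant does not depend on the parameters $m$ and $I$ in Lemma~\ref{lem:stable}. We may therefore fix in advance an integer $2\le m=O_d(\kappa)$ such that all these bounds are at most $H^m$.

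\medskip\noindent\textbf{Setting up.}
Apply Lemma~\ref{lem:variety} with $m+1$ in place of $m$. Replace $T$ by $qT$ and $|\cdot|$ by $|\cdot|/\theta$; it suffices to prove the conclusion after these changes. For $j<d$ and $z\in B(H^{m+1})^{d-1}$, the map $A_j(z)$ has $\lesssim a$ coordinates, each with a moderate number of values on $B(H^{m+1})$. So the hypothesis of Lemma~\ref{lem:stable} holds for some $b$ with $1\le b\lesssim a$. Let $I$ be an integer with $\omega\le I\lesssim1$, to be specified below, and put $\beta=2dmb/I$. Apply Lemma~\ref{lem:stable} to obtain $x$, and replace $T$ by the multiple given there. Write $A_j=A_j(x)$.

We have $N(A_j;H^3,H)\le H^b$. Lemma~\ref{lem:linear}, with $M=H$ and $r=\lceil b\rceil$, gives an integer $1\le q_j\le H^2$ and a map $\Pi_jy=\sum_{k\le r}(\ell_{j,k}\cdot y)w_{j,k}$. The vectors $\ell_{j,k}$ and $w_{j,k}$ lie in $B(H^{O(1)})$, and
\begin{equation}\label{eq:pi}
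|A_j(q_jy-\Pi_jy)|\le H^{O(1)}\|y\|_\infty\qquad\text{for all }y\in\Z^n.
\end{equation}
Put $\mathbf b_j=(A_jw_{j,k})_{k\le r}$. It follows from \eqref{eq:pi} that
\begin{equation}\label{eq:absorb}
\text{if $\|w\|_\infty$ and $|y+A_jw|$ are bounded, then $|q_jy|_{\mathbf b_j}$ is bounded.}
\end{equation}
Call an $S$-linear map to $\Z^n$, with $\max S=j$, \emph{thin} if it has the form $\sum_{k\le r}\lambda_kw_{j,k}$, where the $\lambda_k$ are $S$-linear integer forms of bounded height.

\medskip\noindent\textbf{The objects to be constructed.}
We will define $S$-linear maps $W_S$ to $\Z^n$ for all $\emptyset\ne S\subsetneq[d]$. For $|S|\ge2$ the map $W_S$ will be thin, and $W_{\{j\}}(u)-p_ju_j$ will be thin for some bounded positive integer $p_j$.

Write $v[\nu]$ for the coefficient of $s^\nu$ in a polynomial $v$. Given $u=(u_1,\dots,u_j)$, we say that $v$ is \emph{regular to order $\nu$} for $u$ if the following hold for all $0\le\nu'\le\nu$:
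\begin{itemize}
\item $v[\nu']=0$ if $\nu'\notin\Omega_j$;
\item $v[\nu']=W_{S\cup\{j\}}(u)$ if $\nu'=\omega_S$ for some $S\subseteq[j-1]$.
\end{itemize}

For $j=1,\dots,d$ in turn we will construct a tower $\mc U_j\subseteq\mc U_{j-1}\times\Z^n$ of length $j$, the maps $W_S$ with $\max S=j$, and a polynomial $v_j=v_j^u$ for each $u\in\mc U_j$. This polynomial will be regular to order $\omega$ if $j<d$, and to order $\omega-1$ if $j=d$. It will have degree at most $I(4I)^{j-1}+\omega$. Finally, it will be a bounded lift in direction $j$ along
\begin{equation}\label{eq:curve}
z(s)=\big(x_1+s^{\omega_1}v_1(s),\ \dots,\ x_{j-1}+s^{\omega_{j-1}}v_{j-1}(s),\ x_j,\ \dots,\ x_{d-1}\big),
\end{equation}
where $v_i=v_i^{(u_1,\dots,u_i)}$.

Suppose that the levels before $j$ are complete. Then \eqref{eq:curve} depends only on $u'=(u_1,\dots,u_{j-1})$. It is a curve, because adding $s^{\omega_i}$ times a lift in direction $i<d$ to the $i$th component of a curve gives a curve. Its size is bounded, and its degree is at most $(4I)^{j-1}$ by induction, using $I\ge\omega$. So Lemma~\ref{lem:stable} applies to it.

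\begin{claim}\label{claim:coeff}
Let $1\le\nu\le\omega$, let $z$ be as in \eqref{eq:curve}, and let $v$ be regular to order $\nu-1$ for $u=(u',u_j)$. If $\nu\notin\Omega_j$, then the coefficient of $s^\nu$ in $A_j(z(s))v(s)$ is $A_jv[\nu]$. If $\nu=\omega_S$ with $S\subseteq[j-1]$, then this coefficient is $A_jv[\nu]+P(u)$, where $P$ is an $(S\cup\{j\})$-linear map determined by $x$ and the maps $W$ already defined.
\end{claim}

\begin{proof}[Proof of claim]
Expand by multilinearity. Apart from $A_jv[\nu]$, each term involves a coefficient of $v$ of order less than $\nu$ and coefficients of the $z_i$, with orders summing to $\nu$. By regularity, the term vanishes unless all these orders lie in $\Omega_j$. This proves the first assertion.

If $\nu=\omega_S$, then by Fact~\ref{fact:unique} the orders are of the form $\omega_{S'}$, for disjoint and possibly empty sets $S'$ with union $S$. The coefficient of $v$ is then $W_{S'\cup\{j\}}(u)$. The coefficient $z_i[\omega_{S'}]$ is $x_i$ if $S'=\emptyset$. Otherwise it vanishes unless $\omega_{S'}\in\omega_i+\Omega_i$, which means that $\max S'=i$, and in that case it is $W_{S'}(u)$. So every remaining term is $(S\cup\{j\})$-linear.
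\end{proof}

\medskip\noindent\textbf{Order zero.}
Let $W_{\{j\}}(u)=q_ju_j-\Pi_ju_j$. Fix $u'\in\mc U_{j-1}$. For $y\in\{0,\dots,H-1\}^n$, the vector $q_jy-\Pi_jy$ is bounded, and so is its image under $A_j$, by \eqref{eq:pi}. Give $y$ the colour that Lemma~\ref{lem:stable} assigns to this vector. These colourings define a tower of length $j$. For each $u$ in the tower, $W_{\{j\}}(u)$ has a bounded lift $v$, and this lift is regular to order $0$.

\medskip\noindent\textbf{From order $\nu-1$ to order $\nu$.}
Suppose that we have a $\gamma$-tower of length $j$, and for each $u$ in it a bounded lift $v$ that is regular to order $\nu-1$. If $\nu\in\Omega_j$ is not of the form $\omega_S$, there is nothing to do. Otherwise, we first arrange that
\begin{equation}\label{eq:target}
|A_j(v[\nu]-W(u))|\text{ is bounded for every $u$ in the tower,}
\end{equation}
where $W(u)$ is the value that regularity prescribes for $v[\nu]$. If $\nu\notin\Omega_j$ then $W=0$, and \eqref{eq:target} holds by Claim~\ref{claim:coeff}.

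If $\nu=\omega_S$, we have to define $W=W_{S\cup\{j\}}$. By Claim~\ref{claim:coeff}, $|P(u)+A_jv[\nu]|$ is bounded on the tower. By \eqref{eq:absorb} and Fact~\ref{fact:tower}, there is a bounded $K$ such that $|q_jP(u)|_{\mathbf b_j}\le K$ with probability at least $H^{-d\gamma}$. The map $P$ has order $|S|+1<d$, since we never treat $j=d$ and $\nu=\omega$. Apply Theorem~\ref{thm:tensor} to $q_jP$, with the seminorm $|\cdot|_{\mathbf b_j}/K$ and the exponent $d\gamma$ (we check below that $d\gamma\le a/2$). Then apply Fact~\ref{fact:entries} to the error term. We obtain
\[
q'q_jP=P_1-A_jW+E',
\]
where $q'$ is a bounded positive integer, $P_1$ is $(d\gamma\kappa,H^\kappa)$-structured, $W$ is thin, and the entries of $E'$ have bounded seminorm $|\cdot|$. Using Fact~\ref{fact:tower}, pass to an $O_d(\kappa^2\gamma)$-tower on which the integer forms of $P_1$ vanish. On this tower, $|A_j(q'q_jv[\nu]-W(u))|$ is bounded. Multiply by $q'q_j$ all the lifts $v$ at level $j$, and all the previously defined maps $W_{S'}$ with $\max S'=j$. This preserves their properties and gives \eqref{eq:target}.

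It remains to correct the coefficient of order $\nu$. Fix $u'$, and choose a representative of each colour class in the colouring associated with $u'$. For $y\in\{0,\dots,H-1\}^n$ with representative $y_0$, let $v^y$ be the lift belonging to $(u',y-y_0)$, and put
\[
k^y=v^y[\nu]-W(u',y-y_0).
\]
Both $\|k^y\|_\infty$ and $|A_jk^y|$ are bounded. Refine the colouring according to the colour that Lemma~\ref{lem:stable} assigns to $k^y$. If $y$ and $y'$ now have the same colour, then they have the same representative, and $k^y-k^{y'}$ has a bounded lift $\tilde v$ of degree at most $I(4I)^{j-1}$. The polynomial
\[
v^y-v^{y'}-s^\nu\tilde v
\]
is a bounded lift of degree at most $I(4I)^{j-1}+\omega$. It is regular to order $\nu$ for $(u',y-y')$, because all the prescribed coefficients are additive in $u_j$. This completes the step, and hence the construction.

\medskip\noindent\textbf{The size of the final tower.}
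We may start with $\gamma=\beta$. There are at most $d(\omega+1)$ steps, and each replaces $\gamma$ by at most $O_d(\kappa^2\gamma)+\beta$. So $\gamma\lesssim\beta=2dmb/I$ throughout, with an implicit exponent that does not depend on $I$. As $mb\lesssim a$, we can choose $I\lesssim1$ so that $d\gamma\le a/2$ throughout. In particular $\mu_H^d(\mc U_d)\ge H^{-a/2}$.

\medskip\noindent\textbf{The coefficient of order $\omega$.}
Apply Claim~\ref{claim:coeff} with $j=d$ and $\nu=\omega$, and put $T'=q_dP$ and $\mathbf b=\mathbf b_d$. By \eqref{eq:absorb}, $|T'(u)|_{\mathbf b}$ is bounded for all $u\in\mc U_d$. The proof of the claim shows that
\[
P(u)=\sum_\pi T(y_1^\pi,\dots,y_d^\pi).
\]
Here $\pi$ ranges over the partitions of $[d]$ into at least two non-empty blocks. We set $y_i^\pi=W_S(u)$ if $i$ is the largest element of a block $S$, and $y_i^\pi=x_i$ otherwise.

Suppose that $\pi$ has a block $S$ with $|S|\ge2$. Expanding the thin map $W_S$ writes the corresponding term as $\sum_{k\le r}\lambda_kh_k$, where the $\lambda_k$ are $S$-linear integer forms of bounded height and the $h_k$ are $([d]\setminus S)$-linear. For the partition into singletons, replace $W_{\{j\}}(u)$ by $p_ju_j$ for one $j$ at a time. Each replacement changes the term by a sum of the same kind. Hence $p_1\cdots p_dq_dT-T'$ is $(O_d(r),K)$-structured for a bounded $K$. Since $r=\lceil b\rceil\lesssim a$, the lemma follows.
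\end{proof}

\section{From multilinear maps to polynomials}\label{sec:deduction}

We use the standard decoupling inequality (compare \cite{CTV06,JKSW}). It follows by applying Jensen's inequality to each variable in turn.

\begin{fact}\label{fact:decouple}
Let $\mc E(X_1,\dots,X_d)$ be an event of probability at least $\rho$ depending on independent random objects $X_1,\dots,X_d$. Take $k$ independent copies of each $X_j$. With probability at least $\rho^{k^d}$, the event holds for all $k^d$ choices of one copy of each $X_j$.
\end{fact}

\begin{lemma}\label{lem:lazy}
Let $n\ge3$ and $\eta\ge0$, and let $T$ be a $d$-linear map from $(\Z^n)^d$ to a real normed space. Suppose that $\Pr_{u\sim\mu_2^d}[\|T(u)\|\le\eta]\ge\rho>0$. Then $T=\sum_{k\le r}g_kh_k+E$ with $r\le(\log n)^{O_d(1)}\log(2/\rho)$. Here each $g_k$ is an integer form with entries in $\{0,1\}$, each $h_k$ is multilinear in the remaining variables, and the entries of $E$ have norm at most $\eta\exp((\log n)^{O_d(1)})$.
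\end{lemma}

\begin{proof}
If $\log(2/\rho)>n$, we can take the $g_k$ to be the coordinates of $u_1$. Otherwise let $L=C'\log n$ for a large constant $C'=C'(d)$, and put
\[
l=\lceil2L^{C_d}\rceil,\qquad H=2^l,\qquad a=l^d\log(2/\rho).
\]
Then $a\le2^L$ and $H\ge\max(n^2,\exp(L^{C_d}))$. The measure $\mu_H$ is the law of $\sum_{0\le i<l}2^iy_i$ for independent $y_i\sim\mu_2$. So Fact~\ref{fact:decouple} gives
\[
\Pr_{u\sim\mu_H^d}[\|T(u)\|\le H^d\eta]\ge\rho^{l^d}\ge H^{-a}.
\]
Apply Theorem~\ref{thm:tensor} with the seminorm $\|\cdot\|/(H^d\eta)$, or with the discrete seminorm if $\eta=0$, and divide by $q$. Finally, expand the positive and negative parts of each integer form in binary, moving the signs and powers of $2$ into the other factor. This multiplies the number of terms by $O(L^{c_d}\log H)=(\log n)^{O_d(1)}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:ball} and~\ref{thm:main}]
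Let $I_1,\dots,I_d\subseteq[n]$ be disjoint. Let $T$ be the $d$-multilinear form consisting of the terms of $f$ with one variable from each $I_j$. Fix the variables outside these sets so that the small-ball probability remains at least $\rho$. Take two independent copies $\xi^{(j)},\tilde\xi^{(j)}$ of the variables in each $I_j$. The alternating sum of $f-z$ over the $2^d$ choices of copies equals
\[
T(\xi^{(1)}-\tilde\xi^{(1)},\dots,\xi^{(d)}-\tilde\xi^{(d)}).
\]
The vectors $(\xi^{(j)}-\tilde\xi^{(j)})/2$ are distributed as restrictions of $\mu_2$. By Fact~\ref{fact:decouple}, $T$ (padded with zero entries) satisfies the hypothesis of Lemma~\ref{lem:lazy} with $\rho^{2^d}$ in place of $\rho$. This proves the assertion about $d$-multilinear forms.

For general $f$, put $p=\lceil2/\eps\rceil$. If $p>n$ we use the trivial decomposition into $n$ binary products. Otherwise, partition $[n]$ into $p$ parts of size at most $2n/p$. At most $2n^d/p\le\eps n^d$ monomials of degree $d$ have two variables, counted with multiplicity, from the same part. Every other monomial of degree $d$ belongs to exactly one of the $\binom pd\le(3/\eps)^d$ forms $T$ obtained by choosing $d$ parts. Adding the decompositions of these forms proves Theorem~\ref{thm:ball}. Theorem~\ref{thm:main} is the case $\eta=0$.
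\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Implicit constants may depend on $d$ and on the distribution. We first treat the leading part of a polynomial.

\begin{claim}\label{claim:top}
Let $1\le e\le d$, and let $F$ be a polynomial of degree at most $e$ with $\Pr[F(X)=z]\ge\delta>0$. Then the degree-$e$ part $F_e$ of $F$ is a sum of $(\log n)^{O(1)}\log(2/\delta)$ binary products of degree $e$.
\end{claim}

\begin{proof}[Proof of claim]
For some constant $c\in(0,1)$, we can sample $X$ as follows. Choose a set $A\subseteq[n]$ by including each index independently with probability $c$. For $i\in A$, let $X_i$ be a fixed integer plus a sum of $d$ independent uniform bits. For $i\notin A$, sample $X_i$ from a suitable residual distribution. Let $\mc F$ be the family of sets $A$ with $\Pr[F(X)=z\mid A]\ge\delta/2$. Then $\Pr[A\in\mc F]\ge\delta/2$.

Let $A\in\mc F$. After further conditioning, there is a point $x_0$ such that $F(x_0+y_1+\dots+y_e)=z$ with probability at least $\delta/2$, for independent uniform $y_j\in\{0,1\}^A$. Let $T$ be the symmetric $e$-linear form with $T(x,\dots,x)=e!\,F_e(x)$. The alternating sum of $F$ over two copies $y_j,y_j'$ of each vector is $T(y_1-y_1',\dots,y_e-y_e')$. Apply Fact~\ref{fact:decouple} and Lemma~\ref{lem:lazy} to the restriction of $T$ to $A$, and then set all $e$ arguments equal. Each integer form becomes a polynomial with coefficients in $\{0,\dots,e!\}$. So the restriction of $F_e$ to $A$, and hence to any subset of $A$, is a sum of $(\log n)^{O(1)}\log(2/\delta)$ binary products.

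Next, let $B\subseteq[n]$ contain each index independently with some probability $c'\le c/2$. We show that
\begin{equation}\label{eq:cover}
\mathbb E\min_{A\in\mc F}|B\setminus A|=O(\log(2/\delta)).
\end{equation}
Sample $A$ conditioned on $A\in\mc F$, one index at a time, and let $\pi_i$ be the conditional probability that $i\in A$ given the earlier choices. By the chain rule for relative entropy, $\sum_i\mathbb E\,\mathrm{KL}(\pi_i\,\|\,c)\le\log(2/\delta)$, where $\mathrm{KL}$ is the relative entropy of two Bernoulli laws. Hence $\sum_i\Pr[\pi_i<c/2]=O(\log(2/\delta))$. Couple $A$ and $B$ using independent uniform $U_i\in[0,1]$, with $i\in A$ when $U_i\le\pi_i$ and $i\in B$ when $U_i\le c'$. Then $i\in B\setminus A$ implies $\pi_i<c/2$, and \eqref{eq:cover} follows.

Assign each index independently and uniformly to one of $\lceil2d/c\rceil$ parts, and apply \eqref{eq:cover} to each union of $e$ parts. For some outcome, we can delete a set $Y$ of $O(\log(2/\delta))$ indices so that every union of at most $e$ parts is contained in a member of $\mc F$. The terms of $F_e$ that involve $Y$ form a sum of $|Y|$ binary products $x_ih_i$. By inclusion--exclusion, the rest of $F_e$ is an integer combination of its restrictions to the $O(1)$ unions of at most $e$ parts. The claim follows.
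\end{proof}

For $e=d,d-1,\dots,0$ we now construct a polynomial $f^{(e)}$ of degree at most $e$ and an event $\mc E_e$ on which $f^{(e)}(X)=z$. Start with $f^{(d)}=f$ and $\mc E_d=\{f(X)=z\}$. Given $f^{(e)}$ and $\mc E_e$ with $e\ge1$, Claim~\ref{claim:top} writes the degree-$e$ part of $f^{(e)}$ as $\sum_{k\le r_e}g_kh_k$, with $r_e\le(\log n)^{O(1)}\log(2/\Pr[\mc E_e])$. Each $g_k(X)$ takes $n^{O(1)}$ integer values. So there are integers $c_k$ such that
\[
\mc E_{e-1}=\mc E_e\cap\{g_k(X)=c_k\text{ for all }k\}
\]
has probability at least $n^{-O(r_e)}\Pr[\mc E_e]$. Put $f^{(e-1)}=f^{(e)}-\sum_k(g_k-c_k)h_k$.

Each of the $d$ steps multiplies $\log(2/\Pr[\mc E_e])$ by at most $(\log n)^{O(1)}$. The constant $f^{(0)}$ equals $z$, since $\mc E_0$ is non-empty. Collecting the terms subtracted at all steps gives the required identity, and all the equations $g_k(X)=c_k$ hold on $\mc E_0$.
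\end{proof}

\end{document}
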